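\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem*{theorem}{\textsc{Theorem}}
\newtheorem*{proposition}{\textsc{Proposition}}
\newtheorem*{lemma}{\textsc{Lemma}}
\newtheorem*{corollary}{\textsc{Corollary}}
\theoremstyle{definition}
\newtheorem*{remarks}{\textsc{Remarks}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bB}{\mathbf B}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\Gn}{G^\natural}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fb}{\overline F}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Int}{Int}

\title{Regularity of twisted characters in arbitrary characteristic}
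\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a non-archimedean local field, $\bG$ a connected reductive $F$-group, $\theta$ an $F$-automorphism of $\bG$, and $\omega$ a character of $\bG(F)$. Lemaire proved that the $(\theta,\omega)$-twisted character of an admissible representation of finite length is a locally constant function on the regular set. We prove that this function is locally integrable, that it represents the character on the whole group, and that its product with $|D|^{1/2}$ is locally bounded, where $D$ is the Weyl discriminant. No hypothesis is made on $F$, $\bG$, $\theta$ or $\omega$. For $\theta=\mathrm{id}$ and $\omega=1$, this extends Harish-Chandra's regularity theorem to all reductive groups over local fields of positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}\label{objects}
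Let $F$ be a non-archimedean local field and $\bG$ a connected reductive group over $F$. Let $\bG^\natural$ be a twisted $\bG$-space over $F$ with a rational point. Concretely, $\bG^\natural=\bG\theta$ for an $F$-automorphism $\theta$, with $x\cdot g\theta\cdot y=xg\theta(y)\theta$. Each $\gamma\in\bG^\natural$ defines an automorphism $\Int(\gamma)$ of $\bG$, with differential $\Ad(\gamma)$. Put $G=\bG(F)$ and $\Gn=\bG^\natural(F)$. Fix a character $\omega$ of $G$ and a Haar measure $d\gamma$ on $\Gn$.

An \emph{$\omega$-representation} $(\Pi,V)$ of $\Gn$ consists of a smooth complex representation $(\pi,V)$ of $G$ and a map $\Pi:\Gn\to GL(V)$ such that
\[
\Pi(x\gamma y)=\omega(y)\,\pi(x)\Pi(\gamma)\pi(y)\qquad(x,y\in G,\ \gamma\in\Gn).
\]
We always assume that $\pi$ is admissible and of finite length. The character of $\Pi$ is the distribution $\Theta_\Pi(\phi)=\tr\int\phi(\gamma)\Pi(\gamma)\,d\gamma$ on $\Gn$.

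Write $\det(t+1-\Ad(\gamma);\fg)=\sum_i D_i(\gamma)t^i$, and let $D$ be the first of the $D_i$ that is not identically zero on $\bG^\natural$. The \emph{regular} elements are those with $D(\gamma)\ne0$. They form an open set $\Gn_{\rm reg}$ whose complement has measure zero. The main theorem of Lemaire's paper \cite[5.8]{L} shows that on $\Gn_{\rm reg}$, and even on the larger set of quasi-regular elements, $\Theta_\Pi$ is given by a locally constant function. We denote this function by $\Theta_\Pi$ too. Its behaviour near the remaining elements is left open in \cite[1.4, 1.8]{L}.

\subsection{}\label{main}
We settle that question in every characteristic.

\begin{theorem}
Let $F$, $\bG$, $\bG^\natural$, $\omega$ and $\Pi$ be as in \ref{objects}.
\begin{enumerate}
\item The function $\Theta_\Pi$ is locally integrable on $\Gn$, and
\[
\Theta_\Pi(\phi)=\int_{\Gn}\phi(\gamma)\Theta_\Pi(\gamma)\,d\gamma\qquad\text{for all }\phi\in C_c^\infty(\Gn).
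\]
\item For every compact set $\Omega\subset\Gn$, the function $|D|^{1/2}\Theta_\Pi$ is bounded on $\Omega\cap\Gn_{\rm reg}$.
\item The function $\Theta_\Pi$ is locally in $L^{1+\epsilon}$, for some $\epsilon>0$ depending only on $\bG^\natural$.
\end{enumerate}
\end{theorem}

\begin{remarks}
The exponent $1/2$ cannot be lowered. If $\bG$ is split and $\pi$ is the normalized induction of the trivial character of a Borel subgroup, then $|D|^{1/2}\Theta_\pi$ is a non-zero constant on the regular elements of a split maximal torus. We do not determine the best $\epsilon$ in (3).

In positive characteristic, (2) does not imply the integrability in (1). For $GL_2$ in characteristic $2$ one has $D=\tr^2/\det$, and $|D|^{-1/2}$ is not locally integrable.\hfill$\blacksquare$
\end{remarks}

\subsection{}
In characteristic zero, (1) and (2) are due to Harish-Chandra \cite{HC1} in the untwisted case. Clozel \cite{Cl} extended local integrability to $\theta$ of finite order and $\omega=1$. Sharp forms of (3) are studied in \cite{GGH}.

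In positive characteristic, untwisted local constancy is again due to Harish-Chandra \cite{HC2}. Local integrability was proved by Rodier \cite{Ro} for $GL_n$ in characteristic $p>n$. Lemaire \cite{L1,L2,L3} proved it for $GL_n$, $SL_n$ and their inner forms in all characteristics, including some twisted cases. Cluckers, Gordon and Halupczok \cite{CGH} obtained it near the identity for sufficiently large $p$. Tsai \cite{Ts} deduces it from local character expansions when $p$ does not divide the order of the Weyl group, and also discusses the bound by $|D|^{-1/2}$ in that setting.

Aizenbud, Avni, Gourevitch, Kazhdan and Sayag are developing an approach through the Chevalley map. It gives a new proof for cuspidal representations of $GL_n$ \cite{AGKS1,AAGKS1}, and a first step for unitary groups in odd characteristic \cite{AAGKS2}.

The expectation that (1) and (2) hold in all characteristics is stated by Meyer and Solleveld \cite[\S1]{MS2}. Witte \cite{Wi} used their character formula on the building to treat the conjugates of a maximal torus containing a maximal split torus. To our knowledge, neither (1) nor (2) was known for general groups in small characteristic, even for untwisted cuspidal characters.

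\subsection{}
The proof uses no exponential map, no nilpotent orbits and no sum over maximal tori. It starts from the Schneider--Stuhler complexes \cite{SS}, in the form given by Meyer and Solleveld \cite{MS1}. These express $\Theta_\Pi(\gamma)$ as a sum over the facets fixed by $\gamma$ in a large convex part of the building. Three further arguments control this sum.

First, we count the fixed facets in coordinates that come from Grothendieck's simultaneous resolution. These coordinates are defined only over an extension of $F$. A volume bound in the spirit of Oesterl\'e \cite{Oe} shows that only the degree of this extension matters, and not its ramification.

Second, the sum is a polynomial in the truncation parameter, as in Arthur's local trace formula \cite{A1}. This turns it into a weighted orbital sum; a formula of this kind for general representations was conjectured by Bezrukavnikov and Kazhdan \cite{BK}. We centre the weight at a typical fixed facet, which removes the logarithmic factors and gives (2). This step resembles the correction of weights in \cite{A2}.

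Third, for (1) we integrate over $\gamma$ before summing over the facets. The stabilizer of each facet contains a fixed open subgroup of a minimal parabolic subgroup, and $D$ is rarely small on the cosets of such a subgroup.

\subsection{}
Chapter 2 contains estimates that involve no group theory. Chapter 3 sets up the character formula on the building and studies the small values of $D$. Chapter 4 counts the facets fixed by a regular element; it does not involve $\Pi$. Chapter 5 proves the theorem, first near elements that fix a point of the building, and then in general by the descent of Deligne and Casselman \cite{De,Ca}.

\subsection{}
We write $\fo$, $\varpi$ and $q$ for the ring of integers of $F$, a uniformizer, and the order of the residue field. The normalized absolute value $|\cdot|$ and the valuation $v=-\log_q|\cdot|$ are extended to an algebraic closure $\Fb$. Bold letters denote algebraic groups, ordinary letters their $F$-points, and gothic letters their Lie algebras. For a compact subgroup $J$ of $G$, the operator $e_J$ on $V$ is the average of $\pi$ over $J$. The letter $C$ denotes a positive constant that may change from line to line. Statements are referred to by the number of their subsection.

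\section{Volumes and lattice points}

In this chapter we fix a smooth closed $F$-subvariety $\mathbf X$ of an affine space $\mathbb A^N$, of pure dimension $n$.

\subsection{The measure attached to a system of rational functions}\label{volume}
A \emph{system of degree $\le d$} consists of an extension $E/F$ of degree $\le d$, not necessarily separable, and of $n$ fractions $f_i=a_i/b_i$, where $a_i,b_i\in E[x_1,\dots,x_N]$ have degree $\le d$. Put
\[
X_f=\{x\in\mathbf X(F): b_i(x)\ne0\text{ and }|f_i(x)|\le1\text{ for all }i\}.
\]
In an $F$-analytic chart of $\mathbf X(F)$ we have $df_1\wedge\dots\wedge df_n=j(y)\,dy$, where $j$ takes values in $E$. The densities $|j(y)|\,dy$ define a measure $\mu_f$ on $X_f$. It does not change if $E$ is enlarged.

\begin{proposition}
For each $d$ there is a constant $C$ such that $\mu_f(X_f)\le C$ for every system $f$ of degree $\le d$.
\end{proposition}

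\begin{proof}
The norm $N_{E/F}(b_i)$ is a multiple of $b_i$ of bounded degree. It has coefficients in $F$ and the same zeros as $b_i$ in $F^N$. We take it as the denominator of $f_i$. Let $(e_j)$ be an $\fo$-basis of the ring of integers $\fo_E$, and write $f_i=\sum_je_jf_{ij}$. The $f_{ij}$ are fractions of bounded degree with coefficients in $F$, and they take values in $\fo$ on $X_f$.

For $J=(j_1,\dots,j_n)$ put $f_J=(f_{1j_1},\dots,f_{nj_n})$. Expanding the exterior product gives $\mu_f\le\sum_J\mu_{f_J}$ on $X_f$. Each $f_J:X_f\to\fo^n$ is $F$-analytic. By change of variables, $\mu_{f_J}(X_f)$ is the integral over $y\in\fo^n$ of the number of points of $f_J^{-1}(y)$ at which $f_J$ is \'etale. Such points are isolated in the intersection of $\mathbf X$ with $n$ hypersurfaces of bounded degree. B\'ezout's inequality \cite[Example 8.3.1]{Fu} bounds their number in terms of $\mathbf X$ and $d$.
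\end{proof}

\subsection{Sublevel sets}\label{sublevel}
For a polynomial $Q$, let $\|Q\|$ be the largest absolute value of a coefficient.

\begin{proposition}
For all $d$ and $k$ there are $C,\epsilon>0$ with the following property. If $f$ is a system of degree $\le d$ over $E$, and $Q\in E[y_1,\dots,y_n]$ is non-zero of degree $\le k$, then
\[
\mu_f\{x\in X_f:|Q(f(x))|\le\eta\|Q\|\}\le C\eta^{\epsilon}\qquad(0<\eta\le1).
\]
\end{proposition}

\begin{proof}
We may assume that $\|Q\|=1$ and, by \ref{volume}, that $\eta$ is small in terms of $k$. Let $S$ be the set to be measured. We use induction on $k$, for all $d$ at once. If $k=0$ then $S$ is empty.

Suppose that some partial derivative, say $\partial_1Q$, has norm $\ge\eta^{1/2}$. By induction, the part of $S$ where $|\partial_1Q(f)|\le\eta^{3/4}$ has measure $\le C\eta^{\epsilon/4}$. To treat the rest, choose $a\in F$ with $\eta\le|a|<q\eta$, and consider the system $f'=(Q(f)/a,f_2,\dots,f_n)$. It has bounded degree, $S\subset X_{f'}$, and $\mu_{f'}=|\partial_1Q(f)/a|\,\mu_f$ on $S$. By \ref{volume}, the rest of $S$ has measure $\le C\eta^{1/4}$.

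Suppose now that all partial derivatives have norm $<\eta^{1/2}$. In characteristic zero, all non-constant coefficients of $Q$ are then $O(\eta^{1/2})$, so $S$ is empty. In characteristic $p$, we can write $Q=Q_1^p+R$ with $\|R\|<\eta^{1/2}$, where $Q_1$ has coefficients in $E^{1/p}$, norm $1$ and degree $\le k/p$. On $S$ we have $|Q_1(f)|\le\eta^{1/(2p)}$. Since $[E^{1/p}:E]=p$, the induction hypothesis applies to $Q_1$.
\end{proof}

\subsection{Lattice points in polytopes}\label{lattice}
Let $\Lambda$ be a free $\Z$-module of rank $\le r$. Let $\beta_1,\dots,\beta_s$ be integral linear forms on $\Lambda$ such that the inequalities $\beta_i\le1$ define a bounded subset of $\Lambda\otimes\mathbb R$. For $m\in\Z$ and $z\in\Z^s$ put
\[
\mathcal N(m,z)=\#\{\lambda\in\Lambda:\beta_i(\lambda)+z_i\le m\text{ for all }i\}.
\]

\begin{lemma}
There are an integer $m_0\ge1$ and a constant $C$ with the following property. For each $z$ there is a polynomial $p_z$ such that $\mathcal N(m,z)=p_z(m)$ for all large $m\in m_0\Z$, and $|p_z(0)|\le C(1+|z|)^r$.
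\end{lemma}

\begin{proof}
The function $b\mapsto\#\{\lambda:\beta_i(\lambda)\le b_i\text{ for all }i\}$ on $\Z^s$ is piecewise quasi-polynomial \cite{St,Wo}. That is, there are finitely many affine hyperplanes and an integer $m_0$ such that the function is polynomial on the intersection of each cell of the arrangement with each coset of $m_0\Z^s$.

The point $(m-z_i)_i$ stays in one cell for $m\ge M$, where $M\in m_0\Z$ can be chosen with $1+|z|\le M\le C(1+|z|)$. This gives $p_z$. For $m\ge M$ we have $\mathcal N(m,z)\le Cm^r$, so $\deg p_z\le r$. Interpolating at $M,2M,\dots,(r+1)M$ gives $|p_z(0)|\le CM^r$.
\end{proof}

\section{Twisted characters and the building}

From now on, $\bH$ is the adjoint group of $\bG$, $r$ is its absolute rank, and $\cI$ is the Bruhat--Tits building of $H$. The group $\operatorname{Aut}(\bH)(F)$ acts on $\cI$ with compact stabilizers. Both $G$ and $\Gn$ act through it. An element $\gamma\in\Gn$ is called \emph{bounded} if it fixes a point of $\cI$. We write $\cI^\gamma$ for the set of facets $\sigma$ with $\gamma\sigma=\sigma$.

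Let $G^1$ be the subgroup of $G$ generated by the compact subgroups. It is open and stable under all automorphisms, and $|\omega|=1$ on it. It acts on the set of facets with compact stabilizers and finitely many orbits.

\subsection{Regular elements (recollections)}\label{recall}
We use the following results of \cite{L}. Let $\gamma\in\Gn$ be regular.
\begin{enumerate}
\item[(a)] The automorphism $\Int(\gamma)$ stabilizes a Borel pair $(\bB_\gamma,\bT_\gamma)$ of $\bG$, with $\bT_\gamma$ defined over $F$. Moreover $D(\gamma)$ is the product of $\det(1-\Ad(\gamma);\fg/\ft_\gamma)$ and a non-zero constant depending only on $\bG^\natural$ \cite[3.11, 3.13, 4.7]{L}. Rescaling $D$, we assume that this constant is $1$.
\item[(b)] For each parabolic subgroup $P$ of $G$, the map $G\times P\to\Gn$ given by $(g,p)\mapsto g^{-1}\gamma gp$ is everywhere submersive \cite[5.4, 5.7]{L}.
\item[(c)] For each compact open subgroup $K$ of $G$, the operator
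\[
{\rm T}_\gamma=\vol(K)^{-1}\int_K\pi(k)^{-1}\Pi(\gamma)\pi(k)\,dk
\]
has finite rank, and $\Theta_\Pi(\gamma)=\tr{\rm T}_\gamma$ \cite[5.8]{L}.
\end{enumerate}

\subsection{The subcomplexes $\Sigma_m(L)$}\label{complexes}
For a facet $\sigma$, let $\fh_\sigma\subset\fh$ be the Lie algebra of the parahoric group scheme of $\sigma$ \cite{BT}. This is an $\fo$-lattice, and $\sigma\mapsto\fh_\sigma$ is equivariant under $\operatorname{Aut}(\bH)(F)$. For a lattice $L$ in $\fh$ and an integer $m\ge0$, let $\Sigma_m(L)$ be the union of the facets $\sigma$ with $\varpi^mL\subset\fh_\sigma$. These sets increase with $m$ and exhaust $\cI$. They are stable under the stabilizer of $L$.

\begin{lemma}
The set $\Sigma_m(L)$ is a finite convex subcomplex of $\cI$. For a fixed $L$ and a fixed apartment $\mathcal A$, it contains $O((1+m)^r)$ facets of $\mathcal A$.
\end{lemma}

\begin{proof}
It is a subcomplex because $\fh_\sigma\subset\fh_{\sigma'}$ when $\sigma'$ is a face of $\sigma$. Let $\mathcal A$ be the apartment of a maximal split torus $A$. For $y\in\mathcal A$, the lattice $\fh_y$ is the direct sum of its intersections with the weight spaces of $A$. The component of weight $0$ does not depend on $y$. The component of weight $\alpha\neq0$ is a monotone function of $\alpha(y)$ that jumps only at walls. Hence $\Sigma_m(L)\cap\mathcal A$ is empty or an intersection of half-apartments. Convexity follows.

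For a fixed facet $\sigma$ and $g\in H$, the condition $g\sigma\subset\Sigma_m(L)$ bounds the operator norm of $\Ad(g^{-1})$ by $Cq^m$. Since $\Ad:\bH\to SL(\fh)$ is a closed immersion, it confines $g$ to a compact set. For $g\in A$ it gives $|v(\alpha(g))|\le m+C$ for all roots $\alpha$. Both finiteness statements follow, because $H$ has finitely many orbits on the facets of $\cI$, and $A$ has finitely many on those of $\mathcal A$.
\end{proof}

\subsection{A trace formula}\label{trace}
Schneider and Stuhler \cite[I.2]{SS} attach to each facet $\sigma$ a decreasing basis $U_\sigma^{(e)}$, $e\ge0$, of compact open subgroups of $G$. These groups are built from the valuations of the root datum and from the filtration of tori by the conditions $v(\chi(t)-1)\ge e$; see also \cite[\S\S3, 5]{MS2}. By transport of structure, the family is equivariant under all $F$-automorphisms of $\bG$.

Put $V_\sigma=V^{U_\sigma^{(e)}}$. For a subcomplex $\Sigma$, let $V_\Sigma$ be the sum of the $V_y$ over the vertices $y$ of $\Sigma$. We fix $e$ so large that $V_{\cI}=V$ and that $\omega$ is trivial on all the $U_\sigma^{(e)}$. Then $\Pi(\gamma)V_\sigma=V_{\gamma\sigma}$ for $\gamma\in\Gn$.

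Meyer and Solleveld proved that, for every convex subcomplex $\Sigma$, the cellular chain complex of $\Sigma$ with coefficients $(V_\sigma)$ is a resolution of $V_\Sigma$ \cite[Theorem 2.4]{MS1}. For $\sigma\in\cI^\gamma$ put
\[
\chi_\gamma(\sigma)=\pm(-1)^{\dim\sigma}\tr(\Pi(\gamma);V_\sigma),
\]
with the sign $+$ exactly when $\gamma$ preserves the orientation of $\sigma$. If $\Sigma$ is finite, convex and stable under $\gamma$, the Hopf trace formula gives
\[
\tr(\Pi(\gamma);V_\Sigma)=\sum_{\sigma\in\cI^\gamma,\ \sigma\subset\Sigma}\chi_\gamma(\sigma).\tag{$*$}
\]

\begin{lemma}
\begin{enumerate}
\item For each $\gamma_0\in\Gn$ there is $C$ such that $|\chi_\gamma(\sigma)|\le C$ for all $\gamma\in G^1\gamma_0$ and $\sigma\in\cI^\gamma$.
\item Let $\gamma$ be regular, and let $L\subset\fh$ be a $\gamma$-stable lattice. Then $\Theta_\Pi(\gamma)=\tr(\Pi(\gamma);V_{\Sigma_m(L)})$ for all large $m$.
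\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\sigma=g\sigma'$ with $g\in G^1$ and $\sigma'$ in a fixed finite set, and put $\delta=g^{-1}\gamma g$. Since $|\omega(g)|=1$, we have $|\chi_\gamma(\sigma)|=|\tr(\Pi(\delta);V_{\sigma'})|$. The elements of $G^1\gamma_0$ that stabilize $\sigma'$ form a compact set. This set contains $\delta$, and the trace is locally constant on it.

(2) Let $K$ be a compact open subgroup of $G$ stabilizing $L$. The space $V_{\Sigma_m(L)}$ is finite-dimensional and stable under $K$ and $\Pi(\gamma)$. So $\Pi(\gamma)$ and ${\rm T}_\gamma$ have the same trace on it. For large $m$ it contains the image of ${\rm T}_\gamma$, and \ref{recall}(c) applies.
\end{proof}

\subsection{Vectors of level $n$}\label{level}
Fix a maximal split torus $A_\circ$ of $G$, a minimal parabolic subgroup containing it, and a special maximal compact subgroup $K_\circ$ adapted to $A_\circ$. Choose a closed embedding $\bG\subset GL_N$ with $K_\circ\subset GL_N(\fo)$. Let $K_n$ be the group of elements of $K_\circ$ congruent to $1$ modulo $\varpi^n$. It is normal in $K_\circ$.

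The next lemma uses the argument of Bernstein's uniform admissibility theorem \cite{Be}. Compare \cite[\S8]{MS2} and \cite[Theorem B]{AGKS2}.

\begin{lemma}
For each lattice $L\subset\fh$ there is an integer $C$ such that $V^{K_n}\subset V_{\Sigma_{Cn}(L)}$ for all $n\ge1$.
\end{lemma}

\begin{proof}
For each simple root $\alpha$, choose $a_\alpha\in A_\circ$ with $|\alpha(a_\alpha)|<1$ on which the other simple roots are trivial. Let $A^+$ be the monoid generated by the $a_\alpha$. The Cartan decomposition gives $G=K_\circ A^+Z(G)\mathcal C$ with $\mathcal C$ compact. As $V$ is finitely generated, it is spanned by the spaces $\pi(ka)V^J$, for $k\in K_\circ$ and $a\in A^+$, where $J$ is a small compact open subgroup. We choose $J$ so that, for every standard parabolic subgroup $MU$ with opposite $M\overline U$, we have $J=(J\cap U)(J\cap M)(J\cap\overline U)$ and $a^{-1}(J\cap\overline U)a\subset J$ for $a\in A^+$.

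Fix a large integer $c$. Write $a=\prod a_\alpha^{m_\alpha}$ as $a'a''$, with $a'=\prod a_\alpha^{\min(m_\alpha,cn)}$. Let $MU$ be the standard parabolic subgroup such that the simple roots of $M$ are those with $m_\alpha\le cn$. Then $a''$ centralizes $M$. If $c$ is large enough, independently of $a$ and $n$, we also have $a'(J\cap U)a'^{-1}\subset K_n$.

For $\xi\in V^J$, the vector $\pi(a'')\xi$ is fixed by $J\cap M$ and by $J\cap\overline U$. Hence $\xi'=e_{J\cap U}\pi(a'')\xi$ lies in $V^J$, and
\[
e_{K_n}\pi(ka)\xi=e_{K_n}\pi(ka')\xi'.
\]
So $V^{K_n}$ lies in the span of the spaces $\pi(ka')V^J$, where $k\in K_\circ$ and all the exponents of $a'$ are at most $cn$. Now $V^J\subset V_{\Sigma_{m_1}(L)}$ for some $m_1$, and $ka'\Sigma_{m_1}(L)=\Sigma_{m_1}(ka'L)\subset\Sigma_{Cn}(L)$.
\end{proof}

\subsection{Small values of the discriminant}\label{small}

\begin{lemma}
There is $\epsilon_0>0$, depending only on $\bG^\natural$, with the following property. Let $\Omega\subset\Gn$ be compact, and let $J$ be a compact open subgroup of a minimal parabolic subgroup $P$. Then there is $C$ such that
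\[
\vol\{p\in J:|D(\gamma p)|\le\eta\}\le C\eta^{\epsilon_0}\qquad(\gamma\in\Omega,\ 0<\eta\le1).
\]
\end{lemma}

\begin{proof}
We first work over $\Fb$. Let $\bB\subset\mathbf P$ be a Borel subgroup. Choose a regular element $\delta$ that normalizes $\bB$. By \ref{recall}(b), applied over the finite extensions of $F$, the morphism $(g,b)\mapsto g^{-1}\delta gb$ from $\bG\times\bB$ to $\bG^\natural$ is smooth. Its image is therefore open. The image is also stable under left and right multiplication by $\bB$, and it contains $\delta$. Since $\delta$ lies in the closure of every Bruhat cell $\bB w\bB\delta$, the image is all of $\bG^\natural$. Thus every coset $\gamma\bB$ contains a regular element.

It follows that $p\mapsto D(\gamma p)$ is a non-zero function on $\mathbf P$ for every $\gamma\in\bG^\natural(\Fb)$. The set of $\gamma$ for which it vanishes to order $>k$ at $p=1$ is Zariski closed. These sets decrease with $k$ and have empty intersection, so one of them is empty. Hence all orders of vanishing are at most some $k_0\ge1$. We take $\epsilon_0=1/k_0$.

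Let $(\gamma_1,p_1)\in\Omega\times J$. Choose analytic coordinates $y_i$ on $P$, centred at $p_1$, such that $D(\gamma_1p)$ vanishes to order $k\le k_0$ along the $y_1$-axis. By the Weierstrass preparation theorem, $D(\gamma p)$ is, near $(\gamma_1,p_1)$, the product of a unit and a monic polynomial of degree $k$ in $y_1$. The coefficients of this polynomial depend on $\gamma$ and on the other $y_i$. If $k\ge1$, a monic polynomial of degree $k$ has absolute value $\le\eta$ only within distance $\eta^{1/k}$ of a root, and so on a subset of $F$ of measure $\le k\eta^{1/k}$. If $k=0$, then $|D|$ is bounded below near $(\gamma_1,p_1)$. We conclude by Fubini's theorem and the compactness of $\Omega\times J$.
\end{proof}

Let $\gamma_0\in\Gn$ fix a point $o\in\cI$, and let $\sigma_0$ be the facet of $o$. Let $K$ be the stabilizer of $o$ in $G^1$. Put $\Omega=K\gamma_0=\gamma_0K$ and $\Sigma_m=\Sigma_m(\fh_{\sigma_0})$. For $\gamma\in\Omega$, let $N_m(\gamma)$ be the number of facets of $\Sigma_m$ that belong to $\cI^\gamma$.

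\begin{proposition}
There is $C$ such that, for all $m,n\ge0$,
\[
\int_{\{\gamma\in\Omega\,:\,v(D(\gamma))\ge n\}}N_m(\gamma)\,d\gamma\le C(1+m)^rq^{-\epsilon_0n}.
\]
\end{proposition}

\begin{proof}
The integral is the sum, over the facets $\sigma$ of $\Sigma_m$, of the volumes of the sets $\{\gamma\in\Omega_\sigma:v(D(\gamma))\ge n\}$, where $\Omega_\sigma=\{\gamma\in\Omega:\gamma\sigma=\sigma\}$. This volume depends only on the $K$-orbit of $\sigma$. Fix an apartment $\mathcal A$ containing $o$. Every $K$-orbit of facets meets $\mathcal A$. By \ref{complexes}, there are $O((1+m)^r)$ orbits in $\Sigma_m$.

Let $\sigma\subset\mathcal A$, and let $K_\sigma$ be its stabilizer in $K$. The set $\Omega_\sigma$ is empty or of the form $\gamma K_\sigma$. The facet $\sigma$ meets a closed sector of $\mathcal A$ with vertex $o$. This sector corresponds to one of finitely many minimal parabolic subgroups $P$, and $K\cap P$ fixes it pointwise. Thus $K\cap P\subset K_\sigma$.

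Averaging over right translations by $K\cap P$ and applying the lemma, we see that $\sigma$ contributes at most $Cq^{-\epsilon_0n}\vol(K_\sigma)$. Its orbit has $\vol(K)/\vol(K_\sigma)$ elements, so the whole orbit contributes at most $Cq^{-\epsilon_0n}$.
\end{proof}

\section{The facets fixed by a regular element}

In this chapter $\gamma\in\Gn$ is regular and bounded. We write $\tau$ for the automorphism of $\bH$ that it defines, and we put $n=v(D(\gamma))$. \emph{All constants, including the implied ones, are independent of $\gamma$.} We identify elements of $\bH$ with inner automorphisms, and write $gY$ for $\Ad(g)Y$.

\subsection{Splitting data}\label{split}
Let $\bH_0$ be the split adjoint group over $\Z$ of the same type as $\bH$. Fix a pinning with Borel subgroup $\bB_0=\bU_0\bT_0$, opposite unipotent group $\bU_0^-$, root system $\Phi$ and Chevalley vectors $e_\beta$. Fix representatives $\dot w\in\bH_0(\Z)$ of the Weyl group. We identify $\bH$ with $\bH_0$ over a finite Galois extension $F_0/F$, once and for all.

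The Lie algebra of $\bH_0$ defines a norm $\|\cdot\|$ on $\fh\otimes\Fb$, and hence a norm on operators. Integral points of $\bH_0$ act by isometries. The norm is equivalent to the maximum norm in an $F$-basis of $\fh$, so Galois conjugation changes it by a bounded factor.

Let $(\bB,\bT)$ be the image in $\bH$ of the pair of \ref{recall}(a). Let $E$ be the compositum of $F_0$ and the splitting field of $\bT$. It is a Galois extension of $F$ of bounded degree. Choose $h\in\bH(E)$ carrying $(\bB_0,\bT_0)$ to $(\bB,\bT)$. Then
\[
\tau_0:=h^{-1}\tau h=t_0\theta_0,
\]
where $t_0\in\bT_0(E)$ and $\theta_0$ preserves the pinning.

The simple roots form a basis of $X^*(\bT_0)$, permuted by $\theta_0$. Multiplying $h$ by an element of $\bT_0(E)$, we can arrange that $\alpha(t_0)=1$ for all but one simple root $\alpha$ in each $\theta_0$-orbit. The remaining value is an eigenvalue of a power of $\tau$. It is a unit, since $\tau$ stabilizes a lattice. So we may assume that $t_0\in\bT_0(\fo_E)$, and then $\tau_0$ is an isometry.

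If a root $\beta$ has a $\theta_0$-orbit of length $l$, then $\tau_0^l$ multiplies $e_\beta$ and $e_{-\beta}$ by mutually inverse units. With \ref{recall}(a) this gives
\[
|\det(1-\tau_0;\mathfrak u_0)|=q^{-n/2},\qquad n\ge0.\tag{$*$}
\]

We use $h$ to identify $X_*=X_*(\bT_0)$ with $X_*(\bT)$, and we fix a norm on $X_*\otimes\mathbb R$. Let $\Gamma\subset\operatorname{Aut}(\Phi)$ be the group generated by the actions of $\tau$ and of $\operatorname{Gal}(E/F)$ on $X_*(\bT)$. There are only finitely many possibilities for $\Gamma$.

Fix an integer $N_1\geq1$ such that the $N_1$-th multiple of any cocharacter of $\bH$ lifts to the derived group $\bG_{\rm der}$. Let $N_2$ be the order of the relative Weyl group of $G$. Put
\[
\Lambda=N_1N_2\,X_*^\Gamma .
\]
The map $\lambda\mapsto\lambda(\varpi)$ identifies $\Lambda$ with a discrete torsion-free subgroup of $H$ that commutes with $\tau$. This subgroup acts freely on $\cI^\gamma$.

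\subsection{Coordinates}\label{coordinates}
Fix representatives $\sigma_i$ of the $H$-orbits of facets. Put
\[
\cY=\{g\in H:g\sigma_i\in\cI^\gamma\text{ for some }i\}.
\]
This is a non-empty open set, stable under left multiplication by $\Lambda$. For $g\in\cY$ we have $\|g^{-1}\tau^{\pm1}g\|\le C$.

The scheme $\bH_0/\bB_0$ is proper and is covered by the translates of the big cell under the $\dot w$. Hence for $g\in H$ we can write
\[
g^{-1}h=\dot w\,\bar u\,x\,t,\qquad \bar u\in\bU_0^-(\fo_E),\quad x\in\bU_0(E),\quad t\in\bT_0(E).
\]
We take the first possible $w$ in a fixed ordering, which makes the decomposition unique. Define $\nu(g)=v(t)\in X_*\otimes v(E^\times)$ by $\langle\beta,v(t)\rangle=v(\beta(t))$. Put
\[
s=t\,\theta_0(t)^{-1},\qquad u=x\cdot(s\tau_0)(x)^{-1}\in\bU_0(E).
\]
Then $t\tau_0t^{-1}=s\tau_0$, and
\[
g^{-1}\tau g=(\dot w\bar u)\,u\,s\,\tau_0\,(\dot w\bar u)^{-1}.
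\]
For $g\in\cY$ it follows that $\|us\|\le C$. Since $\Ad$ is a closed immersion into $SL(\fh)$, the root coordinates of $u$ and the coordinates of $s^{\pm1}$ are bounded. So there is a fixed power $R$ of $q$ such that
\[
|u_\beta|\le R,\qquad|\nu(g)-\theta_0\nu(g)|\le C\qquad(g\in\cY).\tag{$*$}
\]
Replacing $g$ by $\lambda g$, with $\lambda\in\Lambda$, changes $t$ to $t\lambda(\varpi)^{-1}$ and leaves $w,\bar u,x,s,u$ unchanged. In particular $\nu(\lambda g)=\nu(g)-\lambda$.

For fixed $t$, the map $x\mapsto u$ is triangular for the filtration of $\bU_0$ by height. On the $j$-th graded piece it induces $1-s\tau_0$, which is conjugate under $t$ to $1-\tau_0$. Let $d_j$ be the determinant on this piece. Then $|d_j|\le1$, and $\prod_j|d_j|=q^{-n/2}$ by \ref{split}$(*)$. So $x\mapsto u$ is an automorphism of the variety $\bU_0$, with Jacobian of absolute value $q^{-n/2}$.

Write $x=x(u,t)$ for its inverse. Solving height by height shows that the coordinates of $x$ are polynomials in the $u_\beta$, the coordinates of $s^{\pm1}$ and of $t_0^{\pm1}$, and the $d_j^{-1}$. These polynomials have integer coefficients and depend only on $\theta_0$.

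\subsection{The size of $g^{-1}Y$}\label{size}
Let $Y\in\fh\otimes E$ be non-zero. For $g\in\cY$ put
\[
z_Y(g)=\log_q\|g^{-1}Y\|=\log_q\|x\,t\,h^{-1}Y\|.
\]
For $\nu\in\nu(\cY)$, let $\mathcal D_\nu$ be the set of $(u,t)\in\bU_0(\Fb)\times\bT_0(\Fb)$ with $|u_\beta|\le R$ for all $\beta$ and $v(t)=\nu$. Put
\[
b_Y(\nu)=\log_q\ \sup_{(u,t)\in\mathcal D_\nu}\|x(u,t)\,t\,h^{-1}Y\|.
\]
Finally, let $Y_\beta=he_\beta$ be the root vectors of $\bT$.

\begin{lemma}
There are $C,\epsilon>0$, independent of $Y$, such that the following hold for $\nu,\nu'\in\nu(\cY)$ and $g\in\cY$.
\begin{enumerate}
\item $|b_Y(\nu)-b_Y(\nu')|\le C|\nu-\nu'|$.
\item $b_{Y_\beta}(\nu)-b_{Y_\beta}(\nu')=-\langle\beta,\nu-\nu'\rangle+O(1)$.
\item On $\mathcal D_\nu$ we have $\|x^{\pm1}\|\le q^{C(1+n)}$. Moreover
\[
0\le b_Y(\nu(g))-z_Y(g)\le C(1+n).
\]
\item For every $j\ge0$,
\[
\vol\{g\in\cY:\nu(g)=\nu,\ b_Y(\nu)-z_Y(g)\ge j\}\le Cq^{n/2}q^{-\epsilon j}.
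\]
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinates of $x(u,t)th^{-1}Y$ are polynomials in $u$ and Laurent polynomials in $t$, of bounded degree, with coefficients in $E$. The supremum of such a function on $\mathcal D_\nu$ is the largest of the suprema of its monomials. So $b_Y$ is a maximum of affine functions of $\nu$ with bounded slopes. This proves (1).

For $Y=Y_\beta$ the vector is $\beta(t)\,x(u,t)e_\beta$, and $x(u,t)$ depends on $t$ only through $s$. Thus $b_{Y_\beta}(\nu)+\langle\beta,\nu\rangle$ is a maximum of affine functions of $\nu-\theta_0\nu$ with bounded slopes. Now (2) follows from \ref{coordinates}$(*)$.

The bound on $\|x^{\pm1}\|$ follows from the last paragraph of \ref{coordinates}. The rest of (3) follows, because $\|th^{-1}Y\|$ depends only on $v(t)$.

For (4), we may restrict to the elements $g$ with a given $w$. Choose $t_\nu\in\bT_0(E)$ with $v(t_\nu)=\nu$, and $a\in F$ with $|a|=R$. Consider the $\dim\bH$ functions of $g$
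\[
f=\bigl(\bar u_{-\beta},\ u_\beta/a,\ \alpha(t)/\alpha(t_\nu)\bigr),\qquad\beta\text{ positive},\ \alpha\text{ simple}.
\]
They form a system of bounded degree on $\bH\subset\operatorname{End}(\fh)$, in the sense of \ref{volume}. Indeed, the coordinates of $\bar u$, $x$ and $t^{\pm1}$ are fixed regular functions on the big cell, evaluated at $\dot w^{-1}g^{-1}h$, and $u$ is a polynomial of bounded degree in $x$ and $t^{\pm1}$. By \ref{coordinates}$(*)$, the set to be measured is contained in $X_f$.

The form $d\bar u\wedge dx\wedge dt/t$ is the invariant volume form of $\bH_0$. Up to sign, it is preserved by translations and by inversion. Its pull-back under $g\mapsto\dot w^{-1}g^{-1}h$ therefore defines a Haar measure $dg$ on $H$ that does not depend on $h$ or $w$. By the Jacobian computed in \ref{coordinates}, on our set we have
\[
\mu_f=R^{-|\Phi|/2}\,q^{-n/2}\,dg .
\]
Take a coordinate of $x(u,t)th^{-1}Y$ whose supremum on $\mathcal D_\nu$ is $q^{b_Y(\nu)}$. Multiply it by a monomial in the $\alpha(t)/\alpha(t_\nu)$ to clear denominators. The result is $Q(f)$, where $Q$ is a polynomial of bounded degree with $\|Q\|=q^{b_Y(\nu)}$. On our set, $|Q(f)|\le q^{-j}\|Q\|$. So (4) follows from the proposition of \ref{sublevel}.
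\end{proof}

\subsection{The defect}\label{defect}
For a $\Gamma$-orbit $\cO$ in $\Phi$, the sum of the corresponding root spaces of $\bT$ is defined over $F$ and stable under $\tau$. This gives a decomposition $\fh=\ft\oplus\bigoplus_\cO\fh_\cO$. The roots in $\cO$ all have the same restriction $\beta_\cO$ to $\Lambda$.

Since $\tau$ stabilizes a lattice in $\fh$, we can choose $\tau$-stable lattices $L_\ft\subset\ft$ and $L_\cO\subset\fh_\cO$. Choose an $\fo$-basis $\mathcal V_\cO$ of each $L_\cO$. Let $\mathcal V$ consist of the $Y_\beta$ and of the elements of all the $\mathcal V_\cO$. Define the \emph{defect} of $g\in\cY$ by
\[
\kappa(g)=\max_{Y\in\mathcal V}\bigl(b_Y(\nu(g))-z_Y(g)\bigr).
\]
We have $0\le\kappa\le C(1+n)$ by \ref{size}(3). The defect does not change if the vectors $Y$ are rescaled. It is invariant under $\Lambda$, because each $Y\in\mathcal V$ is an eigenvector of $\Lambda$.

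\begin{lemma}
For $g,g'\in\cY$ there is $\lambda\in\Lambda$ such that
\[
|\nu(\lambda g)-\nu(g')|\le C\bigl(1+\kappa(g)+\kappa(g')\bigr).
\]
\end{lemma}

\begin{proof}
Put $c_\beta=z_{Y_\beta}(g)-z_{Y_\beta}(g')$. Let $\varsigma\in\operatorname{Gal}(E/F)$. Then $\varsigma Y_\beta$ is a scalar multiple of $Y_{\varsigma\beta}$, and the scalar cancels in the difference that defines $c_{\varsigma\beta}$. Since $g$ and $g'$ are $F$-rational, we get $c_{\varsigma\beta}=c_\beta+O(1)$. Likewise $\tau Y_\beta$ is a multiple of $Y_{\tau\beta}$, and $g^{-1}\tau Y_\beta=(g^{-1}\tau g)g^{-1}Y_\beta$. Hence $c_{\tau\beta}=c_\beta+O(1)$. So the family $(c_\beta)$ is $\Gamma$-invariant up to $O(1)$.

On the other hand, \ref{size}(2) gives
\[
c_\beta=-\langle\beta,\nu(g)-\nu(g')\rangle+O\bigl(1+\kappa(g)+\kappa(g')\bigr).
\]
As $\Phi$ spans the dual of $X_*\otimes\mathbb R$, the vector $\nu(g)-\nu(g')$ lies within $O(1+\kappa(g)+\kappa(g'))$ of its $\Gamma$-average. This average belongs to $\Lambda\otimes\mathbb R$, so it is at bounded distance from $\Lambda$.
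\end{proof}

\subsection{The weighted count}\label{count}
Choose $g_*\in\cY$ with $\kappa(g_*)\le1+\inf\kappa$. Multiply each $L_\cO$, together with its basis, by a power of $\varpi$ so that
\[
0\le\max_{Y\in\mathcal V_\cO}z_Y(g_*)<1.
\]
This does not affect $\kappa$. For a facet $\sigma$ put
\[
\ell_\cO(\sigma)=\min\{m\in\Z:\varpi^mL_\cO\subset\fh_\sigma\}.
\]
Then $\ell_\cO(\lambda\sigma)=\ell_\cO(\sigma)+\beta_\cO(\lambda)$ for $\lambda\in\Lambda$. We define the \emph{weight} of $\sigma$ as
\[
\rho(\sigma)=1+\min_{\lambda\in\Lambda}\max_\cO|\ell_\cO(\lambda\sigma)|.
\]

\begin{proposition}
\begin{enumerate}
\item We have $\sum_{\sigma\in\Lambda\backslash\cI^\gamma}\rho(\sigma)^r\le Cq^{n/2}$. In particular $\Lambda\backslash\cI^\gamma$ is finite.
\item For $\sigma\in\cI^\gamma$ we have $\rho(\sigma)\le C(1+n)$.
\item If $\sigma_0\in\cI^\gamma$ and $m\ge C(1+n)$, then every $\Lambda$-orbit in $\cI^\gamma$ contains a facet of $\Sigma_m(\fh_{\sigma_0})$.
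\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma=g\sigma_i\in\cI^\gamma$. By the lemma of \ref{defect} and the choice of $g_*$, we can translate $g$ by $\Lambda$ so that
\[
|\nu(g)-\nu(g_*)|\le C(1+\kappa(g)).\tag{$*$}
\]
By \ref{size}(1) and the definition of $\kappa$, we then have $z_Y(g)=z_Y(g_*)+O(1+\kappa(g))$ for all $Y\in\mathcal V$. Moreover $\ell_\cO(g\sigma_i)=\max_{Y\in\mathcal V_\cO}z_Y(g)+O(1)$. Therefore
\[
\rho(g\sigma_i)\le C(1+\kappa(g)).
\]
This proves (2).

Consider the part of $\Lambda\backslash\cY$ where $j\le\kappa<j+1$. By $(*)$, it is represented by elements $g$ for which $\nu(g)$ takes $O((1+j)^r)$ values. Here we use that the ramification index of $E$ is bounded. Apply \ref{size}(4) to each of these values and each $Y\in\mathcal V$. We find that this part has volume at most $C(1+j)^rq^{-\epsilon j}q^{n/2}$. Summing over $j$ gives
\[
\int_{\Lambda\backslash\cY}(1+\kappa(g))^r\,dg\le Cq^{n/2}.
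\]
Let $H_i$ be the stabilizer of $\sigma_i$ in $H$. For fixed $i$, distinct orbits $\Lambda g\sigma_i$ in $\cI^\gamma$ give disjoint subsets $\Lambda\backslash\Lambda gH_i$ of $\Lambda\backslash\cY$, each of volume $\vol(H_i)$. This proves (1).

For (3), write $\sigma_0=g'\sigma_{i'}$ and $\sigma=g\sigma_i$. By the lemma of \ref{defect}, we can translate $g$ so that $|\nu(g)-\nu(g')|\le C(1+n)$. In the coordinates of \ref{coordinates},
\[
g^{-1}g'=\dot w\,\bar u\,x\,(tt'^{-1})\,x'^{-1}\bar u'^{-1}\dot w'^{-1}.
\]
By \ref{size}(3), this operator has norm at most $q^{C(1+n)}$. So $\varpi^mg^{-1}g'\fh_{\sigma_{i'}}\subset\fh_{\sigma_i}$ for $m\ge C(1+n)$. This is the inclusion $\varpi^m\fh_{\sigma_0}\subset\fh_\sigma$.
\end{proof}

\section{Regularity of the character}

The assertions of the theorem of \ref{main} are local. In this chapter we prove them in a neighbourhood of a given element $\gamma_0\in\Gn$. Constants may now depend on $\Pi$ and $\gamma_0$.

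\subsection{A weighted bound for the character}\label{weighted}

\begin{proposition}
There is $C$ such that, for every regular bounded $\gamma\in G^1\gamma_0$,
\[
|\Theta_\Pi(\gamma)|\le C\sum_{\sigma\in\Lambda\backslash\cI^\gamma}\rho(\sigma)^r,
\]
where $\Lambda$ and $\rho$ are attached to $\gamma$ as in chapter 4.
\end{proposition}

\begin{proof}
We first check that $\chi_\gamma$ is invariant under $\Lambda$. An element $\lambda\in\Lambda$ lifts to a cocharacter $N_2\mu$ of $\bG_{\rm der}$. By uniqueness of lifts, $\mu$ is defined over $F$ and fixed by $\Int(\gamma)$. Now $\mu$ is $G$-conjugate to a cocharacter of a maximal split torus of $\bG_{\rm der}$, and the sum of the $N_2$ Weyl translates of such a cocharacter is zero. Hence $a=\mu(\varpi)^{N_2}$ satisfies $\omega(a)=1$. As $a$ commutes with $\gamma$, the operator $\pi(a)$ commutes with $\Pi(\gamma)$. Since $a$ acts on $\cI$ as $\lambda$, we get $\chi_\gamma(\lambda\sigma)=\chi_\gamma(\sigma)$.

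Let $L=L_\ft\oplus\bigoplus_\cO L_\cO$, with the lattices normalized as in \ref{count}. This lattice is $\gamma$-stable. Choose representatives $\sigma$ of the finitely many $\Lambda$-orbits in $\cI^\gamma$ so that the vectors $\ell(\sigma)=(\ell_\cO(\sigma))_\cO$ attain the minimum in the definition of $\rho$.

The group $\Lambda$ acts trivially on $\ft$. So for large $m$, the facet $\lambda\sigma$ lies in $\Sigma_m(L)$ if and only if $\beta_\cO(\lambda)+\ell_\cO(\sigma)\le m$ for all $\cO$. The forms $\beta_\cO$ span the dual of $\Lambda\otimes\mathbb R$ and are permuted by $\beta\mapsto-\beta$. Thus \ref{lattice} applies to them. Its constants are uniform in $\gamma$, because $\Lambda$ and the $\beta_\cO$ depend only on $\Gamma$.

By \ref{trace}$(*)$ and part (2) of the lemma of \ref{trace}, for all large $m\in m_0\Z$ we have
\[
\Theta_\Pi(\gamma)=\sum_\sigma\chi_\gamma(\sigma)\,\mathcal N(m,\ell(\sigma))=\sum_\sigma\chi_\gamma(\sigma)\,p_{\ell(\sigma)}(m).
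\]
The last expression is a polynomial in $m$. It takes the same value infinitely often, so it is constant. We may therefore put $m=0$:
\[
\Theta_\Pi(\gamma)=\sum_\sigma\chi_\gamma(\sigma)\,p_{\ell(\sigma)}(0).
\]
Finally $|\chi_\gamma(\sigma)|\le C$ by \ref{trace}, and $|p_{\ell(\sigma)}(0)|\le C\rho(\sigma)^r$ by \ref{lattice}.
\end{proof}

\subsection{The neighbourhood of a bounded element}\label{bounded}
Suppose that $\gamma_0$ is bounded. We use the notation $\sigma_0$, $\Omega$, $\Sigma_m$, $N_m$ and $\epsilon_0$ of \ref{small}. The set $\Omega$ is a compact open neighbourhood of $\gamma_0$, contained in $G^1\gamma_0$. All its elements stabilize $\sigma_0$.

\begin{proposition}
The theorem of \ref{main} holds on $\Omega$, with any $\epsilon<2\epsilon_0$.
\end{proposition}

\begin{proof}
For $n\ge0$, let $\Omega_n$ be the set of $\gamma\in\Omega$ with $v(D(\gamma))=n$. These sets cover $\Omega\cap\Gn_{\rm reg}$. By \ref{weighted} and \ref{count}(1), we have $|\Theta_\Pi|\le Cq^{n/2}$ on $\Omega_n$. This is assertion (2).

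By \ref{weighted} and parts (2) and (3) of \ref{count}, we also have
\[
|\Theta_\Pi(\gamma)|\le C(1+n)^rN_m(\gamma)\qquad(\gamma\in\Omega_n),
\]
for an integer $m\le C(1+n)$ depending only on $n$. The proposition of \ref{small} then gives
\[
\int_{\Omega_n}|\Theta_\Pi(\gamma)|\,d\gamma\le C(1+n)^{2r}q^{-\epsilon_0n}.
\]
Combining this with the pointwise bound, we get
\[
\int_{\Omega_n}|\Theta_\Pi(\gamma)|^{1+\epsilon}\,d\gamma\le C(1+n)^{2r}q^{(\epsilon/2-\epsilon_0)n}.
\]
The series in $n$ converges when $0\le\epsilon<2\epsilon_0$. This proves local integrability and (3).

It remains to identify the distribution with the function. Let $\phi\in C_c^\infty(\Omega)$. Let $\phi_n$ be the product of $\phi$ and the characteristic function of $\{v(D)\ge n\}$. Then $\phi-\phi_n$ lies in $C_c^\infty(\Gn_{\rm reg})$, where the distribution and the function agree. By dominated convergence, it suffices to show that $\Theta_\Pi(\phi_n)\to0$.

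Since $D$ is a polynomial, there is an integer $c$ such that $\phi_n$ is left invariant under $K_{n+c}$ for all large $n$. By \ref{level}, the image of the operator $\int\phi_n(\gamma)\Pi(\gamma)\,d\gamma$ then lies in $V_{\Sigma_m}$, with $m\le Cn$. This space is stable under $\Pi(\Omega)$. Hence
\[
\Theta_\Pi(\phi_n)=\int_\Omega\phi_n(\gamma)\tr(\Pi(\gamma);V_{\Sigma_m})\,d\gamma .
\]
By \ref{trace}, the trace under the integral is at most $CN_m(\gamma)$ in absolute value. So the proposition of \ref{small} gives $|\Theta_\Pi(\phi_n)|\le C\|\phi\|_\infty(1+n)^rq^{-\epsilon_0n}$, which tends to $0$.
\end{proof}

\subsection{Descent to a Levi subspace}\label{descent}
Suppose now that $\gamma_0$ is not bounded. Let $P=MU$ and $\overline P=M\overline U$ be the opposite parabolic subgroups attached to $\gamma_0$ in \cite[5.6]{L}. They are stable under $\Int(\gamma_0)$. The eigenvalues of $\Ad(\gamma_0)$ have absolute value $<1$ on $\mathfrak u$, equal to $1$ on $\mathfrak m$, and $>1$ on $\overline{\mathfrak u}$. We have $P\ne G$. Otherwise $\gamma_0$ would generate a bounded group of automorphisms of $\bH$, and would fix a point of $\cI$.

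Put $M^\natural=M\gamma_0$. The unnormalized Jacquet module $(\Pi_P,V_P)$ is an $\omega$-representation of $M^\natural$ \cite[5.10]{L}. Its underlying representation is admissible and of finite length. By induction on $\dim\bG$, we may assume that the theorem holds for $\Pi_P$.

By \cite[5.6, Remark 4]{L}, there is a basis $J=J_0\supset J_1\supset\cdots$ of compact open subgroups of $G$ with the following properties. They have Iwahori decompositions $J_i=J_i^+J_i^0J_i^-$ along $U$, $M$, $\overline U$. For $\delta=\gamma_0$, they satisfy
\[
\delta J_i^+\delta^{-1}\subset J_i^+,\qquad\delta J_i^0\delta^{-1}=J_i^0,\qquad\delta^{-1}J_i^-\delta\subset J_i^- .
\]
These groups are the images, in a chart, of the multiples of one lattice by powers of $\varpi$. After discarding finitely many of them, we may assume that the $J_i$ are normal in $J$. The three relations then hold for all $\delta\in J^0\gamma_0$. We may also assume that $\omega$ is trivial on $J$. Finally, we may assume that the absolute values of the eigenvalues of $\Ad(\delta)$ on $\mathfrak u$, $\mathfrak m$ and $\overline{\mathfrak u}$ do not depend on $\delta\in J^0\gamma_0$.

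The following lemma is the argument of Deligne and Casselman \cite{De,Ca}, as twisted in \cite[5.10]{L}. We need it without any regularity assumption on $\delta$.

\begin{lemma}
Let $\delta\in J^0\gamma_0$ and $i\ge0$.
\begin{enumerate}
\item We have $\tr(e_{J_i}\Pi(\delta)e_{J_i})=\tr(\Pi_P(\delta);V_P^{J_i^0})$.
\item The map $(k,\delta')\mapsto k\delta'k^{-1}$ sends $J_i\times J_i^0\delta$ onto $J_i\delta J_i$. Its fibres are the orbits of $J_i^0$, acting by $m\cdot(k,\delta')=(km^{-1},m\delta'm^{-1})$. It carries the product of the normalized Haar measures to the normalized Haar measure of $J_i\delta J_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $A$ be the restriction of $e_{J_i}\Pi(\delta)$ to $V^{J_i}$. The three relations give $A^l\xi=e_{J_i^+}\Pi(\delta)^l\xi$ for $\xi\in V^{J_i}$ and $l\ge1$. The projection $V^{J_i}\to V_P^{J_i^0}$ is surjective by Jacquet's lemma, and it intertwines $A$ with $\Pi_P(\delta)$. The groups $\delta^{-l}J_i^+\delta^l$ exhaust $U$. So if $\xi$ is in the kernel of the projection, then $A^l\xi=\Pi(\delta)^le_{\delta^{-l}J_i^+\delta^l}\xi=0$ for large $l$. Thus $A$ is nilpotent on the kernel, and the traces agree.

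(2) Suppose that $k\in J_i$ conjugates one element of $J_i^0\delta$ to another. By the description of the eigenvalues, $k$ normalizes $\mathfrak p$ and $\overline{\mathfrak p}$. So $k\in M\cap J_i=J_i^0$, which identifies the fibres.

The map induced on $(J_i\times J_i^0\delta)/J_i^0$ is thus injective. Its Jacobian has absolute value
\[
|\det(1-\Ad(\delta');\fg/\mathfrak m)|=|\det(\Ad(\delta);\overline{\mathfrak u})|,
\]
which is a constant $c$. So its image is compact and open, of volume $c\vol(J_i)$. The image lies in $J_i\delta J_i$, whose volume is $[\delta J_i^-\delta^{-1}:J_i^-]\vol(J_i)=c\vol(J_i)$. The two sets therefore coincide, and the assertion on measures follows.
\end{proof}

\begin{proof}[End of the proof of the theorem]
Put $\mathcal U=J\gamma_0J$. By part (2) of the lemma with $i=0$, the formula
\[
\Psi(k\delta k^{-1})=\Theta_{\Pi_P}(\delta)\qquad(k\in J,\ \delta\in J^0\gamma_0\cap M^\natural_{\rm reg})
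\]
defines a function $\Psi$ almost everywhere on $\mathcal U$. This function is in $L^{1+\epsilon}(\mathcal U)$.

Let $\delta\in J^0\gamma_0$ and $i\ge0$. By part (1) of the lemma, the mean of the distribution $\Theta_\Pi$ over $J_i\delta J_i$ equals the mean of the distribution $\Theta_{\Pi_P}$ over $J_i^0\delta$. By the theorem for $\Pi_P$ and part (2) of the lemma, this is the mean of $\Psi$ over $J_i\delta J_i$.

Both $\Theta_\Pi$ and $\Psi$ are invariant under conjugation by $J$. Every double coset of $J_i$ in $\mathcal U$ is $J$-conjugate to one of the form $J_i\delta J_i$. The characteristic functions of these double cosets, for all $i$, span $C_c^\infty(\mathcal U)$. So the distribution $\Theta_\Pi$ is represented by $\Psi$ on $\mathcal U$. This gives (1) and (3) on $\mathcal U$. The exponent $\epsilon$ can be chosen to depend only on $\bG^\natural$, because there are finitely many conjugacy classes of pairs $(P\gamma_0,M\gamma_0)$.

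For $\delta\in J^0\gamma_0$, the characteristic polynomial of $\Ad(\delta)-1$ on $\fg$ is the product of those on $\mathfrak m$ and on $\fg/\mathfrak m$. The constant term of the second factor has a fixed non-zero absolute value. As $\mathcal U$ and $J^0\gamma_0$ are Zariski dense in $\Gn$ and $M^\natural$, it follows that $|D(\delta)|$ is a constant multiple of the absolute value of the discriminant of $M^\natural$ at $\delta$. In particular $\Psi$ is defined and locally constant on $\mathcal U\cap\Gn_{\rm reg}$, so it equals the function $\Theta_\Pi$ there. Assertion (2) on $\mathcal U$ now follows from assertion (2) for $\Pi_P$.
\end{proof}

\subsection{Comment}
In classical terms, the theorem reads as follows. Let $\pi$ be an admissible representation of $G$ of finite length, and let $A$ be an isomorphism from $\pi\otimes\omega$ onto $\pi\circ\theta$. Then the distribution $f\mapsto\tr(\pi(f)A)$ is a locally integrable function on $G$, and its product with $g\mapsto|D(g\theta)|^{1/2}$ is locally bounded.

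The theorem also covers non-connected reductive groups, since each connected component with a rational point is a twisted space.

Finally, it answers the question raised in the remark of \cite[A.6]{L}.

\begin{corollary}
Let $\Pi_1,\dots,\Pi_l$ be $\omega$-representations of $\Gn$ whose underlying representations of $G$ are irreducible and pairwise non-isomorphic. Then the functions $\Theta_{\Pi_i}$ are linearly independent on $\Gn_{\rm reg}$.
\end{corollary}

\begin{proof}
By (1), a linear relation between the functions is a linear relation between the distributions. The distributions are linearly independent by \cite[A.5, A.6]{L}.
\end{proof}

\end{document}
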